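# A proof of Mariño's integrality conjecture for the coloured Kauffman polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Mariño's 2009 conjecture relating the coloured Kauffman and composite HOMFLY invariants, for every framed link and all colours. The orthogonal LMOV conjecture of L. Chen and Q. Chen follows. The main tool is a Frobenius theorem at roots of unity for the two-variable Kauffman skein module of any oriented 3-manifold.

## 1. Introduction

Morton and Lukac [ML] computed the coloured HOMFLY invariants of the Hopf link by treating decorations as symmetric functions and factoring a generating series. String theory predicts a product structure for the generating series of every link. For the HOMFLY polynomial this is the Labastida–Mariño–Ooguri–Vafa (LMOV) conjecture. Mariño [Ma] formulated the unoriented version, which ties the Kauffman and HOMFLY theories together.

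### 1.1 Conventions

Put $\{k\}=q^k-q^{-k}$ and $z=\{1\}$. We treat both framed skein theories at once, with $\iota=0$ for HOMFLY and $\iota=1$ for Kauffman (Dubrovnik form):
$$L_+-L_-=z(L_0-\iota L_\infty),\qquad \text{positive curl}=a,\qquad \bigcirc=\frac{a-a^{-1}}z+\iota .$$
Here $L_\pm$ are the crossings of two upward strands, $L_0$ is the vertical smoothing, and $L_\infty$ is the other smoothing. Evaluation in $S^3$ is written $\langle\cdot\rangle$, with $\langle\emptyset\rangle=1$. A subscript H or K names the theory when needed.

If $Y$ lies in the skein of the solid torus, $Y(K)$ denotes the framed knot $K$ decorated by $Y$. For a link, $Y(L)$ has every component so decorated. The standard colours are $Q_\lambda$ in both theories. The composite HOMFLY colours of [HM] are $Q_{\lambda,\mu}$.

Symmetric function notation follows [Mac]. We write $\mathfrak z_\mu$ for the centraliser order and $\{\mu\}=\prod_j\{\mu_j\}$, and extend these multiplicatively to tuples of partitions. Finally, $\eta_k=1$ for even $k$ and $\eta_k=0$ for odd $k$.

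### 1.2 Results

Let $L=K_1\cup\dots\cup K_n\subset S^3$ have framings $f_1,\dots,f_n$. Take alphabets $x_1,\dots,x_n$ and set
$$Z_G=\sum_{\vec\lambda}\Big\langle\bigcup_iQ_{\lambda^i}(K_i)\Big\rangle_{\rm K}\prod_i(-1)^{f_i|\lambda^i|}s_{\lambda^i}(x_i),$$
$$Z_R=\sum_{\vec\lambda,\vec\mu}\Big\langle\bigcup_iQ_{\lambda^i,\mu^i}(K_i)\Big\rangle_{\rm H}\prod_i(-1)^{f_i(|\lambda^i|+|\mu^i|)}s_{\lambda^i}(x_i)s_{\mu^i}(x_i).$$
Let $\psi_k$ raise $q$, $a$ and all letters of the alphabets to the $k$-th power. Mariño defines series $h$ and $g$ by
$$\log Z_R=\sum_{k\ge1}\frac{\psi_kh}k,\qquad \log Z_G-\tfrac12\log Z_R=\sum_{k\text{ odd}}\frac{\psi_kg}k. \tag{1}$$
Define new alphabets $y_i$ by $p_k(y_i)=\{k\}p_k(x_i)$.

**Theorem A (Mariño's conjecture).** For every framed link, in the basis $\prod_is_{\lambda^i}(y_i)$,

- the coefficients of $z^2h$ lie in $\mathbb Z[z^2,a^{\pm1}]$;
- the coefficients of $zg$ lie in $\mathbb Z[z,a^{\pm1}]$.

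Mariño's $\hat h_{\vec\lambda}$ and $\hat g_{\vec\lambda}$ are $z^n$ times the coefficients of $h$ and $g$. So the theorem says $\hat h_{\vec\lambda}\in z^{n-2}\mathbb Z[z^2,a^{\pm1}]$ and $\hat g_{\vec\lambda}\in z^{n-1}\mathbb Z[z,a^{\pm1}]$. His framing convention differs from ours by the harmless substitution $x_i\mapsto a^{-f_i}x_i$.

For zero framing, Chen and Chen [CC] use the series $Z^{SO}$ whose coefficient of $p_{\vec\mu}(x)/\mathfrak z_{\vec\mu}$ is the Kauffman invariant with $K_i$ coloured by the virtual orthogonal character $p_{\mu^i}$. Write $\log Z^{SO}=\sum_k\psi_k\gamma/k$ and $\gamma=\sum\gamma_{\vec\mu}(q,a)p_{\vec\mu}(x)$.

**Corollary (orthogonal LMOV conjecture, [CC, Conjecture 1.1]).** For every link and every $\vec\mu\neq\emptyset$,
$$\frac{\mathfrak z_{\vec\mu}\,z^2\,\big(\gamma_{\vec\mu}(q,a)-\gamma_{\vec\mu}(q,-a)\big)}{2\{\vec\mu\}}\in\mathbb Z[z,a^{\pm1}].$$

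These results come from a local theorem. Put
$$P_k=\sum_{i=0}^{k-1}(-1)^iQ_{(k-i,1^i)},\qquad T_k=\{k\}P_k .$$
Let $\xi\in\mathbb C$ be such that $\xi^2$ has finite order $d$. Set
$$\mathcal O=\mathbb C(a)[q]_{(q-\xi)},\qquad \varepsilon=\{d\},\qquad e=(-1)^{d-1},\qquad \tau=\iota(1-\eta_d)\{d\}.$$
Then $\mathcal O$ is a discrete valuation ring with uniformiser $\varepsilon$. Section 3 shows that the $T_k$ are defined over $\mathcal O$.

**Theorem B (Frobenius relations).** Let $d\ge2$. The following hold in the skein module over $\mathcal O$ of any oriented 3-manifold.

1. A positive curl multiplies $T_d(K)$ by $ea^d$ modulo $\varepsilon^2$. Also $T_d(\bigcirc)=a^d-a^{-d}+\tau$.
2. At a self-crossing of a knot,
$$T_d(L_+)-T_d(L_-)\equiv e\,T_d(L_0)-\tau\,T_d(L_\infty)\pmod{\varepsilon^2}.$$
3. At a crossing between the components of a two-component link,
$$T_d(L_+)-T_d(L_-)\equiv e\,d\,\varepsilon^2\big(T_d(L_0)-\iota\,T_d(L_\infty)\big)\pmod{\varepsilon^4}.$$

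The $L_\infty$ term in part 2 is present only for odd $d$. This explains the sum over odd $k$ in (1).

### 1.3 Previous results and what is new

The LMOV conjecture was treated by Liu and Peng [LP] for zero framing, and proved for all framings by Liu, Peng and Zhu [LPZ] in October 2026. The statement about $h$ can be deduced from their theorem by taking reverse parallels. They also prove the case $\iota=0$ of Theorem B, whose crossing congruences had been conjectured for prime $d$ in [CLPZ]. The route from such congruences to integrality through cumulants appears in [LPZ], as does Lemma 7 below for $\iota=0$.

On the Kauffman side, the known results were:

- the mod 2 relation of Rudolph and Morton–Ryder [MR];
- checks of Mariño's conjecture for particular links and small colours [Ma, St, M+];
- the Chen–Chen conjecture when all parts of $\vec\mu$ equal 1, asymptotically as $q\to1$, and in some examples [CC].

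To my knowledge, the statement about $g$, the Corollary, and the Kauffman case of Theorem B are new. Pokorny [Po] raised the question of a Dubrovnik analogue of the Bonahon–Wong Chebyshev–Frobenius map, and Theorem B supplies one.

The key step is a rigidity statement, Proposition 5. It confines the relevant cabled crossings to a module with three generators, so that each relation can be checked on a single example. The proof does not depend on [LP] or [LPZ].

## 2. Results used

Let $\mathbb K=\mathbb C(a,q)$.

**(K1) Tangles** [MT, We, BB, AM]. The skein module of a ball with marked boundary points is free. Its rank is the number of matchings of the points, compatible with orientations if $\iota=0$. It is spanned by any family containing one layered tangle for each matching. *Layered* means that the strands are unknotted and lie at distinct heights.

Over $\mathbb K$, the idempotent completion of the Kauffman tangle category is semisimple, with self-dual simple objects $V_\lambda$ whose closures are the $Q_\lambda$. Tensoring with $V=V_{(1)}$ adds or removes one cell in all possible ways. In both theories the framing twist $\theta$ acts on the colour $\lambda$ by $a^{|\lambda|}q^{2c(\lambda)}$, where $c(\lambda)$ is the sum of the contents.

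**(K2) The solid torus** [Tu]. Let $C_m^\pm$ be the $(m,\pm1)$ curve on the boundary of the solid torus, framed by that surface. It is the closure of $(\sigma_1\cdots\sigma_{m-1})^{\pm1}$ with one extra curl of sign $\pm$. Over $\mathbb Z[a^{\pm1},z^{\pm1}]$, the skein algebra of the solid torus is the polynomial algebra on the $C_m=C_m^+$, together with their reverses if $\iota=0$.

**(K3) Characters** [Lu, HM, We, Ko]. The $Q_\lambda$ multiply as the Schur functions of an alphabet $U$ if $\iota=0$, and as its universal orthogonal characters if $\iota=1$. The $Q_{\lambda,\mu}$ are the universal rational characters. Thus $P_k=p_k(U)-\iota\eta_k$, and the identities of Cauchy, Littlewood and Koike read
$$\sum_\lambda Q_\lambda s_\lambda(x)=\exp\sum_k\frac1k\Big(P_kp_k(x)-\frac\iota2p_k(x)^2\Big), \tag{2}$$
$$\sum_{\lambda,\mu}Q_{\lambda,\mu}s_\lambda(x)s_\mu(x)=\exp\sum_k\frac1k\Big((P_k+\bar P_k)p_k(x)-p_k(x)^2\Big). \tag{3}$$
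Here $\bar P_k(K)$ is $P_k$ on the reversed knot. The quantum dimension formula and the Rosso–Jones formula [RJ] give
$$\langle P_k(\bigcirc)\rangle=\frac{a^k-a^{-k}}{\{k\}}+\iota(1-\eta_k),\qquad P_d(C_m^\pm)=\theta^{\pm1/m}P_{dm}+\iota(\eta_{dm}-\eta_d). \tag{4}$$
These hold for $U_q(\mathfrak{gl}_N)$, respectively $U_q(\mathfrak{so}_{2N+1})$, for all large $N$, and hence in the skein.

**(K4) Passing a strand** [Mo, Theorem 4.2], [MPS, §3]. Changing a crossing between an undecorated strand and $T_k(K)$ changes the skein element by $\pm\{k\}^2(J'-\iota J'')$. In $J'$ and $J''$ the decorated knot is deleted, and the strand detours $k$ times along $K$, in one direction or the other.

**(K5) The torus** [MS], [MPS, Theorem 3.10]. If $L_\pm$ are the two stackings of two simple curves on a torus that meet once, then
$$P_d(L_+)-P_d(L_-)=\{d^2\}\big(P_d(L_0)-\iota P_d(L_\infty)\big).$$
The power sums of [MPS] differ from ours by constants, which cancel in (K4) and (K5).

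**(K6) Reduction mod 2** [MR, Theorem 1]. For every framed link,
$$\Big\langle\bigcup_iQ_{\lambda^i,\lambda^i}(K_i)\Big\rangle_{\rm H}\equiv\psi_2\Big\langle\bigcup_iQ_{\lambda^i}(K_i)\Big\rangle_{\rm K}\pmod 2 .$$

We also use two elementary facts. For a link $J$ with $\#J$ components, $z^{\#J}\langle J\rangle$ lies in $\mathbb Z[z,a^{\pm1}]$, and in $\mathbb Z[z^2,a^{\pm1}]$ if $\iota=0$. The HOMFLY evaluation is unchanged when all orientations are reversed.

## 3. Cables in the solid torus

**Lemma 1.** For all $d,m\ge1$,
$$T_d(C_m^\pm)=\pm a^{\pm d}\,[w^{dm}]\exp\sum_k\frac1k\Big(\pm\{dk\}P_kw^k-\frac\iota2\{dk\}^2w^{2k}\Big)+\tau\eta_m. \tag{5}$$

*Proof.* The specialisation $p_k(x)=w^k(u^k-u^{-k})$ kills $s_\lambda$ for every nonempty $\lambda$ that is not a hook. It sends $s_{(N-i,1^i)}$ to $(-1)^iu^{N-1-2i}(u-u^{-1})w^N$. For $N=dm$, the operator $\theta^{\pm1/m}$ acts on this hook by $a^{\pm d}q^{\pm d(N-1-2i)}$. Take $u=q^{\pm d}$ in (2) and use (4). ∎

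The case $d=1$, with the plus sign, has two consequences.

**(a)** By Newton's identities, $T_k$ is a polynomial in $zC_1,\dots,zC_k$ over $\mathbb Z[z,a^{\pm1}]$, and over $\mathbb Z[a^{\pm1}]$ if $\iota=0$. Conversely, $zC_m$ is a polynomial in $T_1,\dots,T_m$ over $\mathbb Q[z,a^{\pm1}]$.

**(b)** All coloured invariants lie in $\mathbb Z[a^{\pm1}]((q))$. Indeed, in plethystic notation the exponential in (5) equals
$$\Big(\frac{1-q^2w^2}{1-w^2}\Big)^{\iota}\sum_ms_{(m)}[zU]\,w^m .$$
So each $s_{(m)}[zU]$ is a $\mathbb Z[a^{\pm1},q^{\pm1}]$-combination of links. Since $z$ is a unit of $\mathbb Z((q))$, every integral symmetric function of $U$ is a polynomial over $\mathbb Z((q))$ in these elements. The same applies with orientations reversed.

Now fix $\xi$, allowing $d=1$. For a 3-manifold $M$, let $\mathcal L(M)$ be the $\mathcal O$-span of the elements $z^{\#J}J$ in the skein module over $\mathcal O[z^{-1}]$. Congruences of skein elements are taken in $\mathcal L(M)$. By (a), $T_k(K)\in\mathcal L(M)$.

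If $d\ge2$ then $z$ is a unit, and $\mathcal L(M)$ is the skein module over $\mathcal O$. In that case (K2) and (a) show that the monomials in the $T_k$ are part of an $\mathcal O$-basis for the solid torus.

The element $\{k\}$ is a unit of $\mathcal O$ unless $d\mid k$. If $d\mid N$, then
$$\{jN\}/\{N\}\equiv j\,\xi^{N(j-1)}\pmod{\varepsilon^2}. \tag{6}$$
This holds because the left side is a Laurent polynomial in $u=q^N$ invariant under $u\mapsto u^{-1}$, so its derivative vanishes at $u=\pm1$. Note also that $\xi^{d(d-1)}=e$.

Define polynomials $\mathsf h_m$ by $\sum_m\mathsf h_m(t_1,\dots,t_m)w^m=\exp\sum_jt_jw^j/j$.

**Lemma 2.** Modulo $\varepsilon^2$,
$$T_d(C_m^\pm)\equiv\pm e^ma^{\pm d}\,\mathsf h_m(\pm T_d,\pm T_{2d},\dots,\pm T_{md})+\tau\eta_m .$$

*Proof.* In (5), the terms $\{dk\}^2$ vanish modulo $\varepsilon^2$. If $d\nmid k$, then $\{dk\}P_k\in\varepsilon\mathcal O\,T_k$. A monomial of weight $dm$ containing one such factor contains at least two, so it also vanishes. For $k=dj$, equation (6) gives $\{dk\}P_k/k\equiv e^jT_{dj}/j$. ∎

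Lemma 2 with $m=1$, together with (4), proves part 1 of Theorem B. Write $\Delta=a^d-a^{-d}+\tau$, which is a unit of $\mathcal O$.

## 4. The crossing relations

In this section $d\ge2$, and all modules are finitely generated over $\mathcal O$ unless they are skein modules of 3-manifolds.

### 4.1 The norm map

Let $H$ be the Hecke algebra on $d$ strands over $\mathcal O$, with basis the positive permutation braids $\sigma_w$. For the trace $\operatorname{tr}(\sigma_w)=\delta_{w,1}$, the dual basis is $\sigma_{w^{-1}}$. Hence
$$\sum_w\sigma_w\alpha\otimes\sigma_{w^{-1}}=\sum_w\sigma_w\otimes\alpha\sigma_{w^{-1}}\qquad(\alpha\in H).$$
So every $H$-bimodule $M$ has the classical norm map (see [GP])
$$N:M/[H,M]\to M,\qquad N(m)=\sum_w\sigma_w\,m\,\sigma_{w^{-1}} .$$

Let $\chi_\lambda$ be the irreducible characters of $H$ over $\mathbb K$, and put $\operatorname{ch}\alpha=\sum_\lambda\chi_\lambda(\alpha)s_\lambda$. The module $\bar H=H/[H,H]$ is spanned by the Coxeter elements of the parabolic subalgebras of types $\mu\vdash d$. Their images under ch are $\prod_iz^{-1}s_{(\mu_i)}[zU]$; see [Ra, GP]. These images are linearly independent and have the same $\mathcal O$-span as the $\{\mu\}p_\mu$. So $\bar H$ has an $\mathcal O$-basis represented by elements $t_\mu\in H$ with $\operatorname{ch}t_\mu=\{\mu\}p_\mu$. Put $t=t_{(d)}$.

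**Lemma 3.**

(i) If $M$ is a projective bimodule, then $M/[H,M]$ is $\mathcal O$-free, and $N(m)\equiv0$ implies $m\equiv0$ modulo $\varepsilon^2$.

(ii) We have $N(t)\in\varepsilon^2H$. If $F$ is a free $\mathcal O$-module and $\sum_\mu c_\mu\otimes N(t_\mu)\in\varepsilon^2(F\otimes H)$, then $c_\mu\in\varepsilon^2F$ for all $\mu\ne(d)$.

*Proof.* (i) It suffices to treat the free bimodule $H\otimes H$. Its quotient is identified with $H$ by $\alpha\mapsto\alpha\otimes1$, and $(\mathrm{id}\otimes\operatorname{tr})N(\alpha\otimes1)=\alpha$.

(ii) The scalar $\operatorname{tr}(N(\alpha)\beta)$ is the trace of the operator $m\mapsto\alpha m\beta$ on $H$. Computed over $\mathbb K$, it is $\sum_\lambda\chi_\lambda(\alpha)\chi_\lambda(\beta)$, the Hall product of $\operatorname{ch}\alpha$ and $\operatorname{ch}\beta$. Therefore
$$\operatorname{tr}(N(t_\mu)t_\nu)=\delta_{\mu\nu}\,\mathfrak z_\mu\{\mu\}^2 .$$
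The diagonal entry is $d\varepsilon^2$ for $\mu=(d)$ and is a unit otherwise. Both claims follow, since the trace form is perfect. ∎

### 4.2 The cabled crossing box

Let $\mathcal B_r$ be the algebra of $(r,r)$-tangles over $\mathcal O$, oriented upward at the endpoints if $\iota=0$. For $\iota=0$, put $\pi=1\in\mathcal B_d$.

For $\iota=1$, let $\pi$ be the projector of $V^{\otimes d}$ onto its summands $V_\lambda$ with $|\lambda|=d$. The eigenvalues of $\theta$ on these summands differ from all its other eigenvalues by units of $\mathcal O$, because they involve a different power of $a$. So $\pi$ is a polynomial in $\theta$ over $\mathcal O$. In particular it lies in $\mathcal B_d$, is central, and slides along any $d$-cable. It kills cups and caps.

In both theories $\pi\mathcal B_d$ has rank $d!$ and is spanned by braids satisfying the Hecke relation. So $\pi\mathcal B_d=H$. The closure of $\alpha\in H$ in the solid torus is $\sum_\lambda\chi_\lambda(\alpha)Q_\lambda$. In particular, the closure of $t$ is $T_d$.

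Put
$$B=(\pi\otimes\pi)\,\mathcal B_{2d}\,(\pi\otimes\pi).$$
This is a bimodule over $H'\otimes H''$, the copies of $H$ on the left and right $d$ strands. Let $I,X,E\in B$ be the $d$-cables of $L_0,L_+,L_\infty$. Everything involving $E$ is omitted when $\iota=0$.

**Lemma 4.** There is a decomposition of bimodules $B=B_I\oplus B_X\oplus B_E\oplus B_P$. Here $B_P$ is projective, and
$$B_I=(H\otimes H)I,\qquad B_X=(H\otimes H)X,\qquad B_E=(H\otimes1)E(H\otimes1)$$
are each identified with $H\otimes H$ by these formulas.

*Proof.* This is a Mackey decomposition. The endpoints form four groups of $d$ points. Call a matching *good* if no chord joins two points of the same group.

*Rank.* We claim that the rank of the free module $B$ is the number of good matchings. For $\iota=0$ this is (K1). For $\iota=1$, let $V_{[r]}$ be the sum of the summands $V_\lambda$ of $V^{\otimes r}$ with $|\lambda|=r$. The branching rule gives
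$$V\otimes V_{[r]}\cong V_{[r+1]}\oplus V_{[r-1]}^{\oplus r}.$$
So $\nu(r_1,r_2,\dots)=\dim\operatorname{Hom}(\mathbf 1,\bigotimes_iV_{[r_i]})$ satisfies
$$\nu(1,r,\dots)=\nu(r+1,\dots)+r\,\nu(r-1,\dots).$$
The number of good matchings on groups of sizes $r_i$ satisfies the same recursion. The two agree when all $r_i=1$, so they always agree. The rank of $B$ is $\nu(d,d,d,d)$, which proves the claim.

*Generators.* In a good matching, complementary pairs of groups are joined by equally many chords. So the matching has a type $(i,j,l)$ with $i+j+l=d$, giving the number of chords on each vertical, diagonal and horizontal pair. For $\iota=0$ we have $l=0$. There are $(d!)^4/(i!\,j!\,l!)^2$ matchings of this type.

Let $b_{ijl}\in B$ consist of six ribbons of these widths, with the two diagonal ribbons crossing positively. Every good matching has a layered lift obtained by attaching braids to some $b_{ijl}$ at the four groups. Every other matching has a layered lift with an internal chord on top, and $\pi$ kills that lift. So the $b_{ijl}$ generate $B$ over
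$$\mathcal A=(H'\otimes H'')\otimes(H'\otimes H'')^{\rm op}.$$

*Counting.* Let $\mathcal P\subset\mathcal A$ be the parabolic subalgebra that braids strands only within each ribbon end of $b_{ijl}$. Braids slide along ribbons, so $\mathcal Pb_{ijl}$ is spanned by $(i!\,j!\,l!)^2$ elements. Also $\mathcal A$ is free over $\mathcal P$ of rank $(d!/(i!\,j!\,l!))^4$. Hence
$$M_{ijl}=\mathcal A\otimes_{\mathcal P}\mathcal Pb_{ijl}$$
is spanned by $(d!)^4/(i!\,j!\,l!)^2$ elements. The source of the surjection $\bigoplus M_{ijl}\to B$ is thus spanned by $\operatorname{rank}B$ elements, so the surjection is an isomorphism.

The types with a ribbon of width $d$ give $B_I$, $B_X$ and $B_E$. For every other type, $\mathcal P$ is a product of matrix algebras over $\mathcal O$, because the quantum integers below $d$ are units. The $\mathcal O$-free module $\mathcal Pb_{ijl}$ is then projective over $\mathcal P$, so $M_{ijl}$ is projective over $\mathcal A$. ∎

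### 4.3 Rigidity

Put $B'=B/[H',B]$, $B''=B/[H'',B]$ and $\bar B=B/([H',B]+[H'',B])$. The norms for $H'$ and $H''$ give maps $N':\bar B\to B''$ and $N'':\bar B\to B'$. Call $b\in\bar B$ *null* if $N'b\equiv0$ and $N''b\equiv0$ modulo $\varepsilon^2$.

**Proposition 5.** The modules $B'$, $B''$ and $\bar B$ are $\mathcal O$-free. Modulo $\varepsilon^2\bar B$, every null element is an $\mathcal O$-combination of
$$(t\otimes t)I,\qquad(t\otimes1)X,\qquad(t\otimes1)E .$$

*Proof.* The quotients and norms respect Lemma 4, so we treat each summand separately.

The quotient $B_P/[H'',B_P]$ is a projective $H'$-bimodule. By Lemma 3(i), the corresponding component of a null element vanishes modulo $\varepsilon^2$.

Sliding along the cables identifies $B_X/[H'',B_X]$ with the regular $H'$-bimodule $H\otimes_HH=H$, by $\alpha\mapsto(\alpha\otimes1)X$. By Lemma 3(ii), this component is congruent to a multiple of $(t\otimes1)X$. The same argument applies to $E$.

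The component in $B_I$ has the form $\sum c_{\mu\nu}(t_\mu\otimes t_\nu)I$. Apply Lemma 3(ii) to each factor. It gives $c_{\mu\nu}\equiv0$ unless $\mu=\nu=(d)$.

These descriptions show that $B''$ and $\bar B$ are free, and $B'$ is free by symmetry. ∎

**Lemma 6.** The element $(t\otimes1)X^{-1}\in\bar B$ is null. Moreover, $(t\otimes t)(X^2-I)=\varepsilon^2b$ for a null element $b\in\bar B$.

*Proof.* The map $\alpha\mapsto(\alpha\otimes1)X^{-1}$ is a map of $H'$-bimodules $H\to B''$. So $N'$ sends $(t\otimes1)X^{-1}$ to $(N(t)\otimes1)X^{-1}\equiv0$. In $\bar B$ this element equals $(1\otimes t)X^{-1}$, and the symmetric argument treats $N''$.

The element $D=X^2-I$ commutes with $H'\otimes H''$. Let $r\in B''$ be the class of $(1\otimes t)D$. Its $H''$-norm is $(1\otimes N(t))D\in\varepsilon^2B$. As $H''$-bimodules, $B_X$ and $B_E$ are free and $B_P$ is projective. Lemma 3 therefore gives
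$$r\equiv(\alpha\otimes t)I\pmod{\varepsilon^2B''}\qquad\text{for some }\alpha\in H .$$

Closing the right $d$ strands inside the ball defines a map $B''\to H$, which sends $(\alpha\otimes t)I$ to $\Delta\alpha$. It sends $r$ to the difference between $d$ strands encircled by $T_d$ and the same strands with the circle pulled off. This difference lies in $\varepsilon^2H$ by (K4). Since $\Delta$ is a unit, $\alpha\equiv0$, and so $r=\varepsilon^2r_1$ for some $r_1\in B''$.

As $r$ commutes with $H'$ and $B''$ is free, $r_1$ also commutes with $H'$. Let $b\in\bar B$ be the class of $(t\otimes1)r_1$. Then $\varepsilon^2b=(t\otimes t)D$ and $N'b=(N(t)\otimes1)r_1\equiv0$. Since $\bar B$ is free, the first equation determines $b$. So the symmetric argument gives $N''b\equiv0$. ∎

### 4.4 Proof of Theorem B, parts 2 and 3

Take a crossing ball in a 3-manifold $M$. Suppose two framed arcs outside it join top left to bottom left and top right to bottom right. Cabling these arcs defines a linear *closure map* $\bar B\to\mathcal L(M)$, because elements of $H'$ and $H''$ slide around them. All copies of $\pi$ slide along the cables and are absorbed by $t$.

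**Self-crossings.** The exterior of a self-crossing has this form. By Proposition 5 and Lemma 6, there are $c_0,c_1,c_2\in\mathcal O$, independent of the knot and of $M$, such that
$$T_d(L_-)\equiv c_0T_d(L_0)+c_1T_d(L_+)+\iota c_2T_d(L_\infty)\pmod{\varepsilon^2}.$$
Test this on the closed 2-braids $\sigma_1^{\pm1}$ in the solid torus. There $T_d(L_0)=T_d^2$ and $T_d(L_\infty)=\Delta$. Lemma 2 and part 1 give
$$T_d(L_\pm)\equiv\tfrac e2\,(T_{2d}\pm T_d^2)+\tau a^{\mp d}.$$
Since $\tau^2\equiv0$, part 2 holds in this example. The elements $1,T_d^2,T_{2d}$ are part of an $\mathcal O$-basis, so the example determines the constants modulo $\varepsilon^2$. Hence part 2 holds in general.

**Mixed crossings.** Write $\sigma_1^{\pm1}=\sigma_1^{1\pm1}\sigma_1^{-1}$ and move the last factor into the exterior. The exterior then has the required form. The closures of $X^2$, $I$, $X$, $E$ are the cables of $L_+$, $L_-$, $L_0$, and $L_\infty$ with one extra positive curl.

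By Proposition 5, Lemma 6 and part 1, there are universal constants with
$$T_d(L_+)-T_d(L_-)\equiv\varepsilon^2\big(c_0'T_d(L_-)+c_1'T_d(L_0)+\iota c_2'T_d(L_\infty)\big)\pmod{\varepsilon^4}.$$
Test this on the $(1,0)$ and $(1,1)$ curves on the boundary of the solid torus. There $T_d(L_-)\equiv ea^dT_d^2$, $L_0=C_2$ and $T_d(L_\infty)=\Delta$. By Lemma 2 the three elements on the right are linearly independent modulo $\varepsilon$, so the example determines the constants modulo $\varepsilon^2$.

In this example (K5) gives
$$T_d(L_+)-T_d(L_-)=\{d\}\{d^2\}\big(T_d(L_0)-\iota T_d(L_\infty)\big).$$
By (6), $\{d\}\{d^2\}\equiv ed\varepsilon^2$ modulo $\varepsilon^4$. This proves part 3. ∎

## 5. Connected invariants

We again allow $d=1$. For skein elements $Y_1,\dots,Y_r$ with disjoint supports in $S^3$, define the cumulant
$$\kappa(Y_1,\dots,Y_r)=\sum_{\Pi}(-1)^{|\Pi|-1}(|\Pi|-1)!\prod_{A\in\Pi}\Big\langle\bigcup_{i\in A}Y_i\Big\rangle ,$$
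where $\Pi$ runs over the set partitions of $\{1,\dots,r\}$. Let $R$ denote a list of further entries. We use three formal properties.

- **Splitting.** The cumulant vanishes if a sphere separates the entries into two nonempty families. This follows from multiplicativity of $\langle\cdot\rangle$.
- **Products.** The usual product formula for cumulants is
$$\kappa(Y\cup Y',R)=\kappa(Y,Y',R)+\sum_{R=R'\sqcup R''}\kappa(Y,R')\,\kappa(Y',R'').$$
- **Merging.** If a crossing change between $Y$ and $Y'$ alters $Y\cup Y'$ by $Y''$, it alters $\kappa(Y,Y',R)$ by $\kappa(Y'',R)$. Indeed, only partitions with $Y$ and $Y'$ in the same block are affected.

**Lemma 7.** If $Y\in\mathcal L(S^3\setminus\bigcup K_i)$, then
$$\kappa\big(Y,T_{k_1}(K_1),\dots,T_{k_r}(K_r)\big)\in\{k_1\}^2\cdots\{k_r\}^2\,\mathcal O .$$

*Proof.* We may take $Y=z^{\#J}J$. The case $r=0$ is clear. For $r>0$, pull $J$ away from the $K_i$ by crossing changes, after which the cumulant is zero. By (K4) and merging, each change at $K_i$ contributes $\pm\{k_i\}^2$ times cumulants of the same form with $K_i$ omitted. The number of components of $J$ is unchanged. Induct on $r$. ∎

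A *labelled link* $(L,k)$ is a nonempty framed link $K_1\cup\dots\cup K_r$ with positive integers $k_i$ on its components. Write $f(K)$ for the framing of $K$, and put
$$S_m(K)=e^{mf(K)}T_{dm}(K),\qquad \omega(L,k)=(d\varepsilon^2)^{1-r}\,\kappa\big(S_{k_1}(K_1),\dots,S_{k_r}(K_r)\big).$$
By Lemma 7, $\omega(L,k)\in\mathcal O$.

**Proposition 8.** In each theory there are $\Omega^0(L,k),\Omega^1(L,k)\in\mathbb Q[a^{\pm1}]$, independent of $\xi$ and $d$, such that
$$\omega(L,k)\equiv\psi_d\Omega^0(L,k)+\tau\,\psi_d\Omega^1(L,k)\pmod{\varepsilon^2}.$$
Moreover, summing over the $2^r$ orientations $o$ of $L$,
$$\Omega^0_{\rm K}(L,k)=\tfrac12\sum_o\Omega^0_{\rm H}(L^o,k). \tag{7}$$

*Proof.* All congruences are modulo $\varepsilon^2$. For a list $R$ of elements $S_m(K)$, put $\omega(Y;R)=(d\varepsilon^2)^{-|R|}\kappa(Y,R)$. By Lemma 7 this is an $\mathcal O$-linear map from $\mathcal L$ of the complement to $\mathcal O$, so it respects congruences.

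Suppose $Y_1,\dots,Y_j$ also have the form $S_m(K)$. By Lemma 7, the first term of the product formula then carries an extra factor $\varepsilon^2$. Iterating,
$$\omega(Y_1\cup\dots\cup Y_j;R)\equiv\sum_{R=R_1\sqcup\dots\sqcup R_j}\ \prod_i\omega(Y_i;R_i). \tag{8}$$
For $j=0$ this says that $\omega(\emptyset;R)$ is 1 if $R$ is empty and 0 otherwise. We obtain four rules, omitting labels equal to 1 from the notation.

*(R1) Lowering a label $m>1$.* The cable $C_m(K)$ has framing $m^2f(K)+m$. So Lemma 2 gives
$$S_m(K)\equiv ma^{-d}\big(S_1(C_m(K))-\tau\eta_m\big)-m\,\mathsf h_m\big(S_1(K),\dots,S_{m-1}(K),0\big),$$
with products placed on parallel copies of $K$. Substitute this and apply (8). The result expresses $\omega(L,k)$ through labelled links with smaller $\sum(k_i-1)$.

*(R2) A self-crossing, with all labels 1.* Let $K',K''$ be the two new components of $L_0$, and let $R$ be the set of remaining components. Then
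$$\omega(L_+)-\omega(L_-)\equiv\sum_{R=R'\sqcup R''}\omega(K'\cup R')\,\omega(K''\cup R'')-\tau\,\omega(L_\infty).$$

*(R3) A mixed crossing, with all labels 1.*
$$\omega(L_+)-\omega(L_-)\equiv\omega(L_0)-\iota\,\omega(L_\infty).$$

*(R4) Initial values.* Split links have $\omega=0$. The $f$-framed unknot with label 1 has $\omega\equiv a^{df}(a^d-a^{-d}+\tau)$.

For $d\ge2$, rules (R2)–(R4) follow from Theorem B, (8), merging and splitting. The signs $e$ disappear because each smoothing changes the parity of the total framing, and $e\tau=\tau$. For $d=1$ the formulas of Theorem B are the defining skein relations, so the rules hold in that case too.

These rules compute $\omega$ modulo $\varepsilon^2$. First use (R1) to make all labels 1. Then induct on the number of crossings in a diagram, switching crossings to reach an unlink. The computation does not depend on $\xi$, and its coefficients are fixed elements of $\mathbb Q[a^{\pm d},\tau]$. Since $\tau^2\equiv0$, the first assertion follows.

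Taking $\xi=1$ shows that $\Omega^0$ is the value of $\omega$ at $q=1$. It is the unique invariant satisfying (R1)–(R4) as equalities with $d=1$ and $\tau=0$. We check that the right side of (7) satisfies the Kauffman version of these rules.

By invariance under global reversal, the right side is the sum over orientations in which any one chosen component has a fixed orientation. For (R1) and (R2), fix the component being modified. Each factor in each product then contains exactly one component of fixed orientation, and the sum over the other orientations factors accordingly.

For (R3), fix the first component. One orientation of the second contributes the $L_0$ term. The other reverses the sign of the crossing and has oriented smoothing $L_\infty$, so it contributes minus the $L_\infty$ term. Rule (R4) is immediate. This proves (7). ∎

## 6. Proof of Theorem A

### Step 1: Expansion in cumulants

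For a labelled link $(J,k)$ with components $J_j$, put
$$W(J,k)=(-1)^{\sum k_jf(J_j)}\,\frac{\kappa\big(T_{k_1}(J_1),T_{k_2}(J_2),\dots\big)}{\prod_j\{k_j\}^2}.$$
For a nonempty tuple of partitions $\vec\mu$, let $L_{\vec\mu}$ be the labelled link with one parallel copy of $K_i$ for each part of $\mu^i$, labelled by that part. Define
$$F_{\rm K}=\sum_{\vec\mu}W_{\rm K}(L_{\vec\mu})\frac{p_{\vec\mu}(y)}{\mathfrak z_{\vec\mu}},\qquad F_{\rm H}=\frac12\sum_{\vec\mu}\sum_oW_{\rm H}(L^o_{\vec\mu})\frac{p_{\vec\mu}(y)}{\mathfrak z_{\vec\mu}} .$$
The logarithm of a moment generating series is the cumulant generating series. So (2) and (3) give
$$\log Z_R=2F_{\rm H}-\sum_k\frac1k\psi_k\Big(z^{-2}\sum_ip_1(y_i)^2\Big),\qquad \log Z_G-\tfrac12\log Z_R=F_{\rm K}-F_{\rm H}. \tag{9}$$

### Step 2: Poles

All coefficients in this step are taken in the variables $y$. They lie in $\mathbb Q[a^{\pm1},q^{\pm1}]$ with the $\{k\}$ inverted. Fix $\xi$, and write $\sim$ for equality up to a series with coefficients in $\mathcal O$.

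By Lemma 7, $\{k_j\}^2W(J,k)\in\mathcal O$ for each $j$. So only the terms with $\vec\mu=d\vec\nu$ can have a pole at $\xi$. Let $\vec\nu$ have parts $k_1,\dots,k_r$, and put
$$c_{\vec\nu}=(-1)^{\sum f_i|\nu^i|}\prod_jk_j^{-2}.$$
By (6), $\{dk_j\}^2\equiv k_j^2\varepsilon^2$ modulo $\varepsilon^4$. Also $(-1)^de=-1$. Hence
$$W(L_{d\vec\nu})\sim c_{\vec\nu}\,d^{\,r-1}\varepsilon^{-2}\,\omega(L_{\vec\nu}).$$

For $j=0,1$ define
$$\Phi^j=\sum_{\vec\nu}c_{\vec\nu}\,\Omega^j_{\rm K}(L_{\vec\nu})\,\frac{p_{\vec\nu}(y)}{\mathfrak z_{\vec\nu}}.$$
These series have coefficients in $\mathbb Q[a^{\pm1}]$ and do not depend on $\xi$. Since $\mathfrak z_{d\vec\nu}=d^r\mathfrak z_{\vec\nu}$, Proposition 8 gives
$$F_{\rm H}\sim\frac{\psi_d\Phi^0}{d\,\varepsilon^2},\qquad F_{\rm K}-F_{\rm H}\sim(1-\eta_d)\frac{\psi_d\Phi^1}{d\,\varepsilon}. \tag{10}$$
The double poles cancel in the difference by (7).

By Möbius inversion, there are series $\phi^0,\phi^1$ with coefficients in $\mathbb Q[a^{\pm1}]$ such that
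$$\Phi^0=\sum_{m\ge1}m^{-3}\psi_m\phi^0,\qquad\Phi^1=\sum_{m\text{ odd}}m^{-2}\psi_m\phi^1 .$$
By (6), $\{dm\}^{-2}\sim(m\varepsilon)^{-2}$ for all $m$, and $\{dm\}^{-1}\sim(m\varepsilon)^{-1}$ for odd $m$. So (10) shows that
$$F_{\rm H}-\sum_{k\ge1}\frac1k\psi_k\Big(\frac{\phi^0}{z^2}\Big)\qquad\text{and}\qquad F_{\rm K}-F_{\rm H}-\sum_{k\text{ odd}}\frac1k\psi_k\Big(\frac{\phi^1}{z}\Big)$$
are regular at every $\xi$. Their coefficients are therefore Laurent polynomials.

Möbius inversion, over all integers or over the odd ones, preserves this property. By (1) and (9), the coefficients of $z^2h$ and $zg$ lie in $\mathbb Q[a^{\pm1},q^{\pm1}]$.

### Step 3: Integrality

Call a series *integral* if its Schur coefficients in $x$ lie in $\mathbb Z[a^{\pm1}]((q))$. This is equivalent to the same condition in $y$, since plethystically $y_i=zx_i$ and $x_i=-(q+q^3+\cdots)y_i$.

An integral series $Z$ with constant term 1 factors, degree by degree, as $\prod_{\mathfrak m}(1-\mathfrak m)^{-c_{\mathfrak m}}$, over monomials $\mathfrak m$ and with $c_{\mathfrak m}\in\mathbb Z$. So $\log Z=\sum_k\psi_k\phi/k$, where $\phi=\sum c_{\mathfrak m}\mathfrak m$ is integral. By §3(b), $Z_R$ and $Z_G$ are integral. Hence $h$ is integral.

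For $g$ we must handle the factor $\frac12$ in (1). Global orientation reversal pairs the equal terms $(\vec\lambda,\vec\mu)$ and $(\vec\mu,\vec\lambda)$ of $Z_R$. For the diagonal terms, use (K6) and $s_\lambda^2\equiv\psi_2s_\lambda$ modulo 2. This gives $Z_R\equiv\psi_2Z_G\pmod2$. So, with a new variable $u$,
$$Z(u)=\frac{Z_R+\psi_2Z_G}2+u\,\frac{Z_R-\psi_2Z_G}2$$
is integral and has constant term 1.

Factor $Z(u)$ as above, with $\psi_ku=u^k$, to obtain an integral series $\phi(u)$. Setting $u=1$ gives $\phi(1)=h$. Setting $u=-1$ gives
$$\psi_2\log Z_G=\sum_{k\text{ odd}}\frac{\psi_k(\phi(-1))}k+\sum_{k\text{ even}}\frac{\psi_kh}k .$$
The last sum is $\frac12\psi_2\log Z_R$. Comparison with (1) yields $\psi_2g=\phi(-1)$. Since $\psi_2$ only doubles exponents, $g$ is integral.

Together with Step 2, this shows that the Schur coefficients of $z^2h$ and $zg$ in $y$ lie in $\mathbb Z[a^{\pm1},q^{\pm1}]$.

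### Step 4: Dependence on $z$

By §3(a), $W_{\rm K}\in\mathbb Q(z)[a^{\pm1}]$ and $W_{\rm H}\in\mathbb Q(z^2)[a^{\pm1}]$. Every $\psi_k$ preserves $\mathbb Q(z^2)$, and $\psi_k$ preserves $\mathbb Q(z)$ for odd $k$. So by (9) the coefficients of $h$ lie in $\mathbb Q(z^2)[a^{\pm1}]$ and those of $g$ lie in $\mathbb Q(z)[a^{\pm1}]$.

An element of $\mathbb Z[q^{\pm1}]\cap\mathbb Q(z)$ is invariant under $q\mapsto-q^{-1}$, and therefore lies in $\mathbb Z[z]$. If it also lies in $\mathbb Q(z^2)$, it lies in $\mathbb Z[z^2]$. This proves Theorem A. ∎

### Proof of the Corollary

By Littlewood's identity,
$$Z^{SO}=Z_G\prod_i\prod_{j\le k}(1-x_{ij}x_{ik})^{-1},$$
where the $x_{ij}$ are the letters of $x_i$. So $\gamma$ is integral by Step 3, and (1) gives
$$\gamma=\sum_is_{(2)}(x_i)+\tfrac12h+g-\tfrac12\psi_2g .$$
The first and last terms are even in $a$. By Theorem A, the part of $z^2\gamma$ that is odd in $a$ has Schur coefficients in $y$ lying in $\mathbb Q[z,a^{\pm1}]$. It is integral, so these coefficients lie in $\mathbb Z[z,a^{\pm1}]$.

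The quantity in the Corollary is the coefficient of $p_{\vec\mu}(y)/\mathfrak z_{\vec\mu}$ in this series. That coefficient is an integer combination of the Schur coefficients. ∎
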